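\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lem}[tm]{Lemma}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{rem}[tm]{Remark}
\newtheorem*{tmPN}{Pontryagin--Naimark Theorem}
\newtheorem*{tmS}{Shkalikov's Theorem}
\newtheorem*{tmP}{Phillips' Theorem}
\newtheorem*{tmF}{Friedrichs' Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}

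\title[Phillips' problem in Krein space]{Phillips' problem in Krein space.
Invariant subspaces and local boundary conditions for hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The local maximal dissipative boundary conditions for a symmetric hyperbolic
system correspond to the maximal nonnegative subspaces of a Krein space that are
invariant under a commutative algebra. We prove that such conditions need not
exist. The example is a formally conservative system of two equations in a
half-plane, with coefficients smooth in the open half-plane. Extended by zero, its
principal coefficients belong to $W^{1,p}(\RR^2)$ for all $p<\infty$, and its
Cauchy problem is solved by no contraction semigroup with finite propagation
speed. The same method gives a commuting sequence of self-adjoint projections in a
Krein space with no common invariant maximal nonnegative subspace. For elliptic
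systems whose principal coefficients tend to zero at the boundary, we show that
local maximal dissipative conditions exist in every bounded open set.
\end{abstract}
\maketitle

\section{Introduction}

We first fix the terminology. Let a separable complex Hilbert space be written as
an orthogonal sum $\mathcal H=\mathcal H^+\oplus\mathcal H^-$. Together with the
form $[x,y]=(x_+,y_+)-(x_-,y_-)$ it is a \emph{Krein space}; it is a
\emph{Pontryagin space} if one of the summands has finite dimension. A subspace on
which $[x,x]\ge0$ is \emph{nonnegative}. The maximal nonnegative subspaces are
exactly the graphs of contractions $\mathcal H^+\to\mathcal H^-$, their
\emph{angular operators} (see \cite{AI}). A bounded operator $A$ is
\emph{self-adjoint in the Krein space} if $[Ax,y]=[x,Ay]$. An operator is
\emph{dissipative} in a Hilbert or Krein space if $\Re(Ax,x)\le0$ or
$\Re[Ax,x]\le0$, respectively, on its domain $\mathcal D(A)$. A densely defined
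dissipative operator in a Hilbert space is \emph{$m$-dissipative} if $1-A$ is
surjective. These are the generators of contraction $C_0$-semigroups.

The basic result on invariant subspaces was proved by Pontryagin \cite{Po} for one
operator and by Naimark \cite{Na} for families.

\begin{tmPN}
Every commuting family of bounded self-adjoint operators in a Pontryagin space has
a common invariant maximal nonnegative subspace.
\end{tmPN}

The known existence theorems in Krein space require more: definitizability
\cite{La}, separation of spectra \cite{He}, an interpolation condition \cite{Py},
or, most often, compactness of an off-diagonal block. The last line of work is due
to Krein, Langer and Azizov; see \cite{AI,KST}, and \cite{LT} for later results. It
led to the following theorem \cite{Sh}, in which all four blocks may be unbounded.

\begin{tmS}
Let $A=(A_{ij})$ be a densely defined operator matrix that is dissipative in the
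Krein space $\mathcal H^+\oplus\mathcal H^-$, and let $-A_{22}$ be $m$-dissipative.
Suppose that for some $\la$ with $\Re\la<0$ the operator $(A_{22}-\la)^{-1}A_{21}$
is bounded and $A_{12}(A_{22}-\la)^{-1}$ is compact. Then the closure of $A$ has an
invariant maximal nonnegative subspace.
\end{tmS}

The question of what remains true for commuting families without such hypotheses is
known as Phillips' problem \cite{Ph2}. It has a concrete form in Phillips' theory
of hyperbolic systems \cite{Ph1}. In an open set $\Omega\subset\RR^d$ consider the
system
\begin{equation}\label{L}
\frac{\partial u}{\partial t}=Lu,\qquad
L=\sum_{j=1}^d\Bigl(A_j\partial_j+\tfrac12(\partial_jA_j)\Bigr)+B,
\end{equation}
where the $N\times N$ matrices $A_j(x)$ are Hermitian and $B(x)$ is skew-Hermitian.
We assume that $A_j\in L^\infty\cap W^{1,2}_{\rm loc}$ and $B\in L^2_{\rm loc}$.
Then $L$ is skew-symmetric on $C_0^\infty(\Omega)$. We call any $m$-dissipative
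extension $G$ of this operator in $L^2(\Omega;\CC^N)$ a \emph{realization} of $L$.
The semidefinite form $\Re(Gu,u)$ vanishes on test functions, so the Schwarz
inequality gives
\begin{equation}\label{weak}
(Gu,v)=-(u,Lv),\qquad u\in\mathcal D(G),\quad v\in C_0^\infty(\Omega).
\end{equation}
Thus $G$ lies between the minimal operator $L_{\min}$ and the maximal operator
$L_{\max}$, and a choice of $G$ is a choice of boundary conditions. The realization
is \emph{local} if
\[
\varphi\,\mathcal D(G)\subset\mathcal D(G)\qquad\text{for every scalar }
\varphi\in C_0^\infty(\RR^d).
\]
This says only that the conditions do not link different boundary points. No trace
theorem and no regularity of the boundary are presupposed.

\begin{tmP}
The quotient $\mathcal D(L_{\max})/\mathcal D(L_{\min})$ with the form
$[u,v]=-(Lu,v)-(u,Lv)$ is a Krein space. The realizations of $L$ correspond
bijectively to its maximal nonnegative subspaces.
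\end{tmP}

Hence realizations always exist. Real functions $\varphi$ act on the quotient as
commuting self-adjoint operators, and the local realizations correspond to their
common invariant maximal nonnegative subspaces. Local realizations exist for
$\Omega=\RR^d$, Lipschitz $A_j$ and bounded $B$ by the work of Friedrichs
\cite{Fr}. For a smooth noncharacteristic boundary and coefficients smooth up to it
they were constructed by Lax and Phillips \cite{LP}. Does every system \eqref{L}
have one? To our knowledge this has remained open.

\emph{Our main aim is to show that the answer is negative, even for two equations
with smooth coefficients in an open half-plane} (Theorem~\ref{main}). No linear
autonomous evolution satisfies this system, does not increase energy, and
propagates with finite speed (Corollary~\ref{speed}). The same happens in the whole
plane with $A_j\in W^{1,p}$ and $B\in L^p$ for all $p<\infty$, just below the
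hypotheses of Friedrichs. Rough coefficients are well known to destroy uniqueness.
The point here is that none of the realizations is local. \emph{Our second aim is
to isolate the obstruction in operator terms.} We show that the Pontryagin--Naimark
theorem fails in Krein space even for projections (Theorem~\ref{proj}). On the
other hand, the compactness supplied by ellipticity restores existence when the
$A_j$ vanish at the boundary (Theorem~\ref{ell}).

The proof forces certain angular operators to be close to measurable functions that
obey a majority rule on a tree, and then shows that no such functions exist. The
probabilistic mechanism is known. It goes back to Tsirelson's equation without a
strong solution \cite{Ts} and to the hierarchical examples of Tsirelson and Vershik
\cite{TV}; for the majority rule see also \cite{AB}. The new step is to enforce it
by a lossless linear network. Nilpotent shifts and infinite product spaces also
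occur in the recent counterexamples to the hyperinvariant and invariant subspace
problems \cite{OA,Cl} (see \cite{Tao}). We use no result of those papers.

\section{Nonexistence of invariant subspaces}

\begin{tm}\label{proj}
In a separable Krein space there is a sequence of commuting bounded self-adjoint
projections that has no common invariant maximal nonnegative subspace.
\end{tm}

The proof is preceded by four lemmas. The decisive one is Lemma~\ref{tree}, on
which Section~3 also rests. Throughout, a matrix $C$ acts on $\CC^k\otimes M$ as
$C\otimes1$.

For a contraction $K$ in a Hilbert space let $\Gamma(K)$ be the set of all pairs
$\{u,v\}=\{x+Kx,x-Kx\}$. For such a pair
\begin{equation}\label{uv}
(u,v)=\|x\|^2-\|Kx\|^2+2i\Im(Kx,x).
\end{equation}
We call $K$ \emph{$T$-admissible} if $\Gamma(K)$ is invariant under $T\oplus T^*$.
This is equivalent to the Riccati equation
\begin{equation}\label{ric}
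T(1+K)-T^*(1-K)=K\bigl(T(1+K)+T^*(1-K)\bigr).
\end{equation}

Fix $k\ge1$ and $0<q<1$. Let $S$ be the shift in $\CC^k$: $Se_m=e_{m+1}$ for $m<k$
and $Se_k=0$. Choose a unitary $F$ such that $Y=F^*(S+S^*)F$ is diagonal, and put
\[
D=\diag(q^{-1},\dots,q^{-k}),\qquad R=DF,\qquad T_q=\frac{S+q^2S^*}{1+q^2}.
\]
Consider the relations
\begin{equation}\label{rel}
x+x'=R(y+z),\qquad x-x'=(R^*)^{-1}(y-z).
\end{equation}
They imply $\|x\|^2-\|x'\|^2=\|y\|^2-\|z\|^2$. Solving them for $y$ and $x'$ (the
Potapov--Ginzburg transform), we get a unitary matrix $U=(U_{ij})$ with
\[
y=U_{11}x+U_{12}z,\qquad x'=U_{21}x+U_{22}z.
\]
Here $U_{11}=2F^*(D+D^{-1})^{-1}$ is invertible, and
$U_{12}=-F^*(D^2-1)(D^2+1)^{-1}F$ has norm less than $1$. For contractions
$Z_1,\dots,Z_k$ in a Hilbert space $M$ put $Z=\diag(Z_1,\dots,Z_k)$. The condition
$z=Zy$ gives $x'=K(Z)x$, where
\begin{equation}\label{K}
K(Z)=U_{21}+U_{22}Z(1-U_{12}Z)^{-1}U_{11}.
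\end{equation}

\begin{lem}\label{basic}
The operator $K(Z)$ is a $T_q$-admissible contraction, and
\[
\|K(Z)-K(Z')\|\le\Lambda\|Z-Z'\|,\qquad\Lambda=(1-\|U_{12}\|)^{-2}.
\]
If $Z$ is self-adjoint, so is $K(Z)$. If $M=\CC$ and all $Z_j=\pm1$, then
$\tr K(Z)=\sum Z_j$.
\end{lem}

\begin{proof}
By \eqref{rel}, $K(Z)$ is a contraction and $\Gamma(K(Z))$ is the image of
$\Gamma(Z)$ under $R\oplus(R^*)^{-1}$. The subspace $\Gamma(Z)$ is invariant under
$Y\oplus Y$, and $RYR^{-1}=q^{-1}S+qS^*$ is a positive multiple of $T_q$. This
proves admissibility. The estimate follows from
\[
K(Z)-K(Z')=U_{22}(1-ZU_{12})^{-1}(Z-Z')(1-U_{12}Z')^{-1}U_{11}.
\]
The map $R\oplus(R^*)^{-1}$ preserves $(u,v)$, so it preserves self-adjointness by
\eqref{uv}. If all $Z_j=\pm1$, then $\Gamma(Z)=\mathcal N\oplus\mathcal N^\perp$
with $\mathcal N=\ker(Z-1)$. Its image is $R\mathcal N\oplus(R\mathcal N)^\perp$,
so $K(Z)$ equals $1$ on $R\mathcal N$ and $-1$ on the orthogonal complement.
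\end{proof}

\begin{lem}\label{diag}
Let $\la_1,\dots,\la_d$ be distinct points of the open upper unit semicircle. For
every $\ve>0$ there is $\delta>0$ with the following property. If $T$ is a
contraction in a Hilbert space, $K$ is a $T$-admissible contraction, and $x_i$ are
unit vectors with $\|(T-\la_i)x_i\|\le\delta$, then
\[
|(Kx_i,x_j)|\le\ve\quad(i\ne j),\qquad|\Im(Kx_i,x_i)|\le\ve.
\]
\end{lem}

\begin{proof}
If the assertion fails, take counterexamples with $\delta\to0$ and pass to their
Hilbert space ultraproduct. Equation \eqref{ric} is preserved. It is therefore
enough to prove that the quantities in question vanish when $Tx_i=\la_ix_i$.

For $|\la|=1$ let $E_\la$ be the orthogonal projection onto
$\ker(T-\la)=\ker(T^*-\bar\la)$. These projections are mutually orthogonal. By the
mean ergodic theorem, the averages of the powers of $\bar\la(T\oplus T^*)$ converge
strongly to $E_\la\oplus E_{\bar\la}$. Hence this projection leaves $\Gamma(K)$
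invariant, and so does $E_{\bar\la}\oplus E_\la$.

Take $\la=\la_i$, $x=x_i$ and $E=E_\la+E_{\bar\la}$. Then $\Gamma(K)$ is invariant
under $E\oplus E$, that is, $K$ commutes with $E$. So $Kx\in\ran E$, and
$(Kx,x_j)=0$ for $j\ne i$. Now let $u=x+Kx$ and $v=x-Kx$. For every $c\in\CC$ the
pair $\{E_\la u+cE_{\bar\la}u,\ E_{\bar\la}v+cE_\la v\}$ belongs to $\Gamma(K)$. By
\eqref{uv},
\[
\Re\bigl(\bar c\,(E_\la u,E_\la v)+c\,(E_{\bar\la}u,E_{\bar\la}v)\bigr)\ge0 .
\]
The number $(E_{\bar\la}u,E_{\bar\la}v)=-\|E_{\bar\la}Kx\|^2$ is real. Taking $c$
purely imaginary, we see that $(E_\la u,E_\la v)$ is real too. Their sum is
$(u,v)$, so $\Im(Kx,x)=0$ by \eqref{uv}.
\end{proof}

For $-k\le s\le k$ let $\Delta(s)$ be the unique matrix of the form
$\diag(-1,\dots,-1,t,1,\dots,1)$, $-1\le t\le1$, with trace $s$. Its $m$-th
diagonal entry is the point of $[-1,1]$ nearest to $s+2m-k-1$.

\begin{lem}\label{sort}
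Fix $k$ and $\ve>0$. If $q$ is small enough, then every self-adjoint
$T_q$-admissible contraction $K$ in $\CC^k$ satisfies $\|K-\Delta(\tr K)\|\le\ve$.
\end{lem}

\begin{proof}
By compactness and \eqref{ric}, it suffices to show that a self-adjoint
$S$-admissible contraction $K\ne-1$ equals $\Delta(\tr K)$. The subspace
$\mathcal N=\ran(1+K)$ is invariant under $S$, so it is spanned by $e_m,\dots,e_k$
for some $m$. On $\mathcal N^\perp$ we have $K=-1$.

On $\Gamma(K)$ consider the form that assigns the number $(u,v')$ to the pairs
$\{u,v\}$ and $\{u',v'\}$. It equals $((1-K^2)x,x')$, so it is Hermitian and
nonnegative. The operator $S\oplus S^*$ is symmetric for this form and nilpotent.
It therefore induces the zero operator on the quotient by the null space of the
form. This means that $S\mathcal N\perp\ran(1-K)$, so $K=1$ on
$e_{m+1},\dots,e_k$. Since $K$ is self-adjoint, $e_m$ is also an eigenvector.
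\end{proof}

We now construct a rooted tree with levels $\TT_n$, $n\ge0$. The root is $o$, and
each $a\in\TT_n$ will have $k_n$ children $a1,\dots,ak_n$. We write $b\succeq a$ if
$b$ is $a$ or a descendant of $a$. Put $\ve_0=1$. Given $\TT_n$ and $\ve_n$, make
the following choices in order.

\begin{enumerate}
\item Put $p_n=2^{n+3}|\TT_n|$, $\Xi_n=\{1,\dots,p_n\}\times\{\pm1\}^{\TT_n}$ and
$d_n=|\Xi_n|$. We write elements of $\Xi_n$ as $\xi=(i,(\sigma_a)_{a\in\TT_n})$.
Choose distinct points $\la_\xi$ of the open upper unit semicircle. Let $\delta$ be
given by Lemma~\ref{diag} for $\ve=\ve_n/d_n$.
\item Choose an integer $h$ with $\sqrt{2/h}\le\delta/2$, and put $l_n=d_nh$.
Choose an even $k_n>l_n$ such that
\begin{equation}\label{kn}
|\TT_n|\,(2l_n+1)\,k_n^{-1/2}\le2^{-n-4}.
\end{equation}
\item Divide the middle $l_n$ elements of $\{1,\dots,k_n\}$ into intervals $I_\xi$
of length $h$, so that for each $i$ the intervals with first coordinate $i$
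together form an interval. The vectors
\[
\zeta_\xi=h^{-1/2}\sum_{m\in I_\xi}\la_\xi^{-m}e_m
\]
are orthonormal, and $\|(S-\la_\xi)\zeta_\xi\|\le\delta/2$. Let
$W_n:\CC^{\Xi_n}\to\CC^{k_n}$ be the isometry with columns $\zeta_\xi$.
\item Choose $q$ so small that $\|T_q-S\|\le\delta/2$ and Lemma~\ref{sort} holds
for $k_n$ and $\ve_n$. Denote the map \eqref{K} for $k_n$ and $q$ by $K_n$, and the
constant of Lemma~\ref{basic} by $\Lambda_n$. Put
$\ve_{n+1}=\ve_n/(6k_n\Lambda_n)$.
\end{enumerate}

Give $X_n=\prod_{m\ge n}\Xi_m$ the product of the uniform probability measures, and
put
\[
M_n=L^2(X_n)=\CC^{\Xi_n}\otimes M_{n+1}.
\]
For $a\in\TT_n$ we regard the sign $\sigma_a$ as a diagonal matrix in
$\CC^{\Xi_n}$. Contractions $Z_1,\dots,Z_{k_n}$ in $M_{n+1}$ determine the
contraction
\[
\Phi_a(Z_1,\dots,Z_{k_n})=\sigma_aW_n^*K_n(Z)W_n\qquad\text{in }M_n.
\]

\begin{lem}\label{tree}
There is no family of contractions $V_a$ in $M_n$ $(a\in\TT_n$, $n\ge0)$ such that
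\begin{equation}\label{rec}
\|V_a-\Phi_a(V_{a1},\dots,V_{ak_n})\|\le\ve_n\qquad\text{for all $n$ and all }a\in\TT_n .
\end{equation}
\end{lem}

\begin{proof}
Suppose that such a family exists.

\emph{Step 1. The operators $V_a$ are close to real functions.} View $\Phi_a(Z)$ as
a $d_n\times d_n$ matrix of operators in $M_{n+1}$, and let $\Psi_a(Z)$ be the real
part of its diagonal part. This is a self-adjoint contraction. Apply
Lemma~\ref{diag} to $K_n(Z)$ and to unit vectors from the subspaces
$\zeta_\xi\otimes M_{n+1}$. It shows that every entry of $\Phi_a(Z)-\Psi_a(Z)$ has
norm at most $\ve_n/d_n$. Hence
\begin{equation}\label{psi}
\|\Phi_a(Z)-\Psi_a(Z)\|\le\ve_n .
\end{equation}

For $m\ge n$ let $\mathcal A_{n,m}$ be the set of self-adjoint contractions in
$M_n$ that commute with multiplication by all functions of $\xi_n,\dots,\xi_m$. We
claim that for $a\in\TT_n$ there is an element of $\mathcal A_{n,m}$ within
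$3\ve_n$ of $V_a$. We use downward induction on $n$. For $n=m$ take
$\Psi_a(V_{a1},\dots,V_{ak_n})$. For $n<m$ choose $Z_j\in\mathcal A_{n+1,m}$ within
$3\ve_{n+1}$ of $V_{aj}$. Then $\Psi_a(Z)\in\mathcal A_{n,m}$ by \eqref{K}. By
\eqref{rec}, Lemma~\ref{basic} and \eqref{psi},
\[
\|V_a-\Psi_a(Z)\|\le\ve_n+3\Lambda_n\ve_{n+1}+\ve_n\le3\ve_n,
\]
which proves the claim.

Let $m\to\infty$ and take a weak limit point of these approximations to $V_a$. It
commutes with the maximal abelian algebra $L^\infty(X_n)$. Hence it is
multiplication by a measurable function $f_a:X_n\to[-1,1]$, and
$\|V_a-f_a\|\le3\ve_n$. It follows that
\begin{equation}\label{frec}
\|f_a-\Phi_a(f_{a1},\dots,f_{ak_n})\|\le5\ve_n .
\end{equation}

\emph{Step 2. The functions obey a majority rule.} For $\omega\in X_{n+1}$ and
$\xi\in\Xi_n$ put
\[
s_a(\omega)=\tr K_n\bigl(f_{a1}(\omega),\dots,f_{ak_n}(\omega)\bigr),\qquad
g_a(\xi,\omega)=\sigma_a\bigl(\Delta(s_a(\omega))\zeta_\xi,\zeta_\xi\bigr).
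\]
The operator in \eqref{frec} is multiplication by a matrix function of $\omega$.
Taking its diagonal entries and using Lemma~\ref{sort}, we get
\begin{equation}\label{fg}
|f_a-g_a|\le6\ve_n\qquad\text{almost everywhere.}
\end{equation}

We regard all these functions as random variables on $X_0$ and ignore null sets.
Let $i_n$ be the first coordinate of $\xi_n$. Let $\mathcal F_n$ be the event that,
for every $a\in\TT_n$, the diagonal of $\Delta(s_a)$ has a constant value
$t_a\in\{\pm1\}$ on the union of the intervals $I_\xi$ with first coordinate $i_n$.
For given $\omega$, each $a$ excludes at most one value of $i_n$. Hence
$\mathcal F_n$ fails with probability at most $|\TT_n|/p_n=2^{-n-3}$. Moreover,
\begin{equation}\label{sign}
g_a=\sigma_at_a\quad\text{on }\mathcal F_n ,
\end{equation}
and both $\mathcal F_n$ and the $t_a$ are determined by $(i_n,\omega)$. So,
conditionally on any value of $(i_n,\omega)$ for which $\mathcal F_n$ holds, the
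$g_a$ with $a\in\TT_n$ are independent fair signs.

Let $\mathcal G_n$ be the event that $\mathcal F_{n+1}$ holds and
$|\sum_jg_{aj}|\ge l_n+1$ for all $a\in\TT_n$. A sum of $k$ independent fair signs
takes any given value with probability at most $k^{-1/2}$. By \eqref{kn},
$\mathcal G_n$ therefore fails with probability at most $2\cdot2^{-n-4}$. Hence
$\mathcal G=\bigcap_{n\ge0}\mathcal G_n$ has probability at least $3/4$.

On $\mathcal G_n$, Lemma~\ref{basic} and \eqref{fg} give
$|s_a-\sum_jg_{aj}|\le6k_n\Lambda_n\ve_{n+1}\le1$, so $|s_a|\ge l_n$. The middle
$l_n$ indices $m$ satisfy $|2m-k_n-1|\le l_n-1$, so the corresponding entries of
$\Delta(s_a)$ all equal $\sgn s_a$. Thus
\begin{equation}\label{maj}
g_a=\sigma_a\sgn\sum_jg_{aj}\qquad\text{on $\mathcal G$, for every vertex }a.
\end{equation}

\emph{Step 3. The majority rule contradicts measurability.} For $m\ge1$ let
$\tau_m$ be the measure preserving involution of $X_0$ that reverses all signs
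$\sigma_b$, $b\in\TT_m$. On $\mathcal G\cap\tau_m\mathcal G$ we have
$g_b\circ\tau_m=-g_b$ for $b\in\TT_m$, by \eqref{sign}. By \eqref{maj} the same
holds on the levels $m-1,\dots,0$. This set has probability at least $1/2$, and
$|g_o|=1$ on it. Hence $\|g_o\circ\tau_m-g_o\|_{L^1}\ge1$ for all $m$. But $g_o$ is
an $L^1$-limit of functions of finitely many coordinates, so this norm tends to
zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{proj}]
For $a\in\TT_n$ put
\[
\mathcal N_a=(\CC^{k_n}\ominus\ran W_n)\otimes M_{n+1},\qquad
\mathcal H_a^+=\mathcal H_a^-=M_n\oplus\bigoplus_{b\succeq a}\mathcal N_b,
\]
and form the Krein space $\mathcal H_a=\mathcal H_a^+\oplus\mathcal H_a^-$.
Identify $M_n\oplus\mathcal N_a$ with $\CC^{k_n}\otimes M_{n+1}$ by embedding $M_n$
through $W_n$ in $\mathcal H_a^+$ and through $W_n\sigma_a$ in $\mathcal H_a^-$.

Define a map $\bigoplus_j\mathcal H_{aj}\to\mathcal H_a$ as follows. The
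$M_{n+1}$-components in the spaces $\mathcal H_{aj}^+$ form a vector $y$, and those
in the spaces $\mathcal H_{aj}^-$ form a vector $z$. Send $\{y,z\}$ to the pair
$\{x,x'\}$ given by \eqref{rel}, and leave all other components unchanged. This is
a bounded bijection that preserves the indefinite form. Composing these maps, we
represent $\mathcal H=\mathcal H_o$ for every $n$ as the
$[\cdot,\cdot]$-orthogonal direct sum of the spaces $\mathcal H_a$, $a\in\TT_n$.
Each decomposition refines the preceding one. So the associated projections $P_a$
are bounded, self-adjoint in the Krein space, and commute.

Let $\mathcal L$ be a maximal nonnegative subspace invariant under all $P_a$. Then
$P_a\mathcal L$ is maximal nonnegative in $\mathcal H_a$, since otherwise
$\mathcal L$ could be enlarged. Let $V_a$ be the compression to $M_n$ of its
angular operator, and put $Z=\diag(V_{aj})$. Given $v\in M_n$, take
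$y=(1-U_{12}Z)^{-1}U_{11}W_nv$. Consider the elements of the subspaces
$P_{aj}\mathcal L$ whose positive parts are the coordinates $y_j\in M_{n+1}$. Their
sum lies in $P_a\mathcal L$. For this sum $z=Zy$, so $x=W_nv$ and $x'=K_n(Z)W_nv$.
Thus its positive part is $v$, and $V_av=\Phi_a(Z)v$. This contradicts
Lemma~\ref{tree}.
\end{proof}

\begin{rem}\rm
The family can be replaced by one operator. Number the projections as
$P_1,P_2,\dots$ and put $A=\sum c_jP_j$, where $0<c_{j+1}\le c_j/3$ and
$\sum c_j\|P_j\|<\infty$. In the unital Banach algebra generated by the $P_j$, the
spectrum of $A$ lies in the Cantor set $\{\sum c_j\eta_j:\eta_j\in\{0,1\}\}$. The
Riesz projection of $A$ for the part $\eta_j=1$ has the same Gelfand transform as
$P_j$. Their difference $Q$ is quasinilpotent and satisfies $Q^3=Q$, so $Q=0$. By
Runge's theorem, $P_j$ is then a norm limit of polynomials in $A$. Hence the
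bounded self-adjoint operator $A$ has no invariant maximal nonnegative subspace.
Applied to $iA$, this shows that compactness cannot be omitted from Shkalikov's
theorem.
\end{rem}

\section{Local boundary conditions}

Let $\Pi=\{x\in\RR^2:|x|<1,\ x_2>0\}$. The following is our main result.

\begin{tm}\label{main}
There is an operator \eqref{L} with $d=N=2$ that has the following properties.
\begin{itemize}
\item[(i)] The coefficients vanish outside $\Pi$ and are $C^\infty$ outside a
Cantor subset of the axis $x_2=0$. The matrices $A_1,A_2$ are real and diagonal.
\item[(ii)] $A_1,A_2\in W^{1,p}(\RR^2)$ and $B\in L^p(\RR^2)$ for every
$1\le p<\infty$.
\item[(iii)] $L$ has no local realization in any open set $\Omega\supset\Pi$. In
particular, it has none in the upper half-plane and none in $\RR^2$.
\end{itemize}
\end{tm}

We need one classical fact \cite{Fr}.

\begin{tmF}
Let the coefficients of \eqref{L} be smooth in an open set $O$. If $u\in L^2$ has
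compact support in $O$ and $Lu\in L^2$, then $u$ is a limit of functions from
$C_0^\infty(O)$ in the graph norm. In particular, if the coefficients belong to
$C_0^\infty(O)$, then $L_{\max}$ is skew-adjoint in $L^2(O)$.
\end{tmF}

We shall build a planar network whose reflection operators would have to satisfy
\eqref{rec}. We describe its parts, prove three lemmas, and then prove the theorem.

\smallskip
\emph{Cross-sections.} For $\xi\in\Xi_n$ let $\alpha_\xi$ be increasing affine maps
of $[0,1]$ onto disjoint closed subintervals of $(0,1)$, each of length
$(1-2^{-n-2})/d_n$. Put
\[
E_m^m=[0,1],\qquad E_n^m=\bigcup_{\xi\in\Xi_n}\alpha_\xi(E_{n+1}^m)\quad(n<m),
\qquad E_n=\bigcap_{m\ge n}E_n^m .
\]
The compact set $E_n\subset(0,1)$ has positive measure. With normalized Lebesgue
measure it is a copy of $X_n$, so we identify $L^2(E_n)$ with $M_n$. The equality
$M_n=\CC^{\Xi_n}\otimes M_{n+1}$ then becomes the unitary map
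\begin{equation}\label{split}
w\mapsto\bigl((\alpha_\xi')^{1/2}\,w\circ\alpha_\xi\bigr)_{\xi\in\Xi_n}.
\end{equation}

\emph{Strips.} Let $\gamma(t,s)$ be a smooth orientation preserving embedding of a
rectangle $[t_0,t_1]\times[0,1]$ into $\Pi$. From now until the end of the proof of
Theorem~\ref{main}, $t$ denotes this coordinate. Extend $\gamma$ to a slightly
larger rectangle and put $b=\gamma_*(\chi_1(t)\chi_2(s)\partial_t)$, where the
nonnegative cut-off functions equal $1$ on the original rectangle. Then $b$ is a
smooth vector field with compact support in $\Pi$. A \emph{strip} consists of these
data, a \emph{colour} $1$ or $2$, and an \emph{index} $\nu\ge0$. It contributes the
operator $-(b\cdot\nabla+\frac12\dv b)$, acting on the component of $u=(u_1,u_2)$
given by its colour. Strips of the same colour will have disjoint supports.

The image of the original rectangle is the \emph{core}. The integral curves of $b$
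that meet the core are \emph{rays}. We parametrize them by the time of the flow,
and so redefine $\gamma$ as a map on $\RR\times[0,1]$. The part $t<t_0$ is the
\emph{lead}. A ray is \emph{active} if $s\in E_\nu$. The \emph{amplitude} of $u$ on
a strip of colour $i$ is $w=(\det\gamma')^{1/2}u_i\circ\gamma$. On amplitudes the
operator of the strip acts as $-\partial_t$.

\smallskip
\emph{Couplers.} Suppose that the cores of two strips of different colours overlap
and that their coordinates $t$ differ there by a constant. Suppose also that either
both have index $\nu$ and the same coordinate $s$, or one has index $\nu$ and
coordinate $s$ while the other has index $\nu-1$ and coordinate $\alpha_\xi(s)$. A
\emph{coupler} is a term of order zero $\beta(t)\eta(s)H$, supported in the
interior of the overlap. Here $H$ is a constant skew-Hermitian $2\times2$ matrix,
$\beta$ and $\eta$ are smooth and real, $\int\beta=1$, and $\eta=1$ on $E_\nu$.
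Different couplers will have disjoint supports.

Let $L_0$ be the sum of the contributions of the strips and couplers. On a pair of
coupled active rays the equation $L_0u=0$ reads $\partial_tw=\beta Hw$, where the
amplitude on a strip of index $\nu-1$ is rescaled as in \eqref{split}. So the
coupler multiplies the pair of amplitudes by $e^H$, which can be any unitary
matrix. If $e^H$ interchanges the two coordinates, we call the coupler a
\emph{switch}.

\smallskip
\emph{Ports.} Let $(\rho,\theta)$ be polar coordinates about a point $c$ of the
axis. The \emph{entrance port} and the \emph{exit port} at $c$ are radial strips of
colour $1$. The first has $t=-\log\rho$ and $\theta\in[\pi/6,\pi/3]$. The second
has $t=\log\rho$ and $\theta\in[2\pi/3,5\pi/6]$. In both, $s$ is an affine function
of $\theta$, and $\chi_2$ is fixed once and for all. Away from their ends the ports
are invariant under dilations about $c$. They are \emph{stopped at radius $r$} if
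their cores reach inwards to $\rho=2r/3$ and their fields are cut off by a fixed
function of $\rho/r$ that vanishes for $\rho\le r/2$.

\smallskip
\emph{Blocks.} Fix $a\in\TT_n$ and write $k=k_n$. Extend $W_n$ to a unitary matrix
$\widehat W$ of order $k$ by adding columns, and put
\[
U^a=\begin{pmatrix}1&0\\0&(\sigma_a\oplus1)\widehat W^*\end{pmatrix}U
\begin{pmatrix}\widehat W&0\\0&1\end{pmatrix},
\]
where $U$ is the matrix that defines $K_n$. If $U$ is replaced by $U^a$ in
\eqref{K}, the compression of the result to the first $d_n$ coordinates is
$\Phi_a(Z)$.

Take the ports at $0$, of index $n$, stopped at radius $1$. In $|x|<1/2$ choose $k$
disjoint closed half-discs of some radius $3\varrho_n$, with centres
$c_1,\dots,c_k$ on the axis. In each of them place the ports at $c_j$, of index
$n+1$, with cores reaching outwards to $\rho=2\varrho_n$. Their inner ends will be
fixed later.

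Write $U^a$ as a product of unitary matrices, each acting on two coordinates. Draw
the corresponding circuit in $\Pi$. It consists of $2k$ smooth oriented arcs, the
\emph{wires}, which lead from the input coordinates $(x,z)$ to the output
coordinates $(y,x')$ and visit the factors in order. The two wires involved in a
factor run together along a short segment. All other intersections are transversal
double points. The wires meet the ports and the small half-discs only near their
ends, which are arranged as follows.
\begin{itemize}
\item The first $d_n$ input wires of $x$ start radially along the sub-sectors
$s\in\alpha_\xi([0,1])$ of the entrance port at $0$. The first $d_n$ output wires of
$x'$ end in the same way on the exit port at $0$.
\item The wire of $z_j$ starts on the exit port at $c_j$, and the wire of $y_j$
ends on the entrance port at $c_j$, radially and within
$\varrho_n<\rho<2\varrho_n$.
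\item The other $k-d_n$ inputs and $k-d_n$ outputs are \emph{free} ends.
\end{itemize}

Thicken the wires to narrow bands with positively oriented coordinates $(t,s)$.
Along the common segments and on the ports, choose the coordinates as required for
couplers, and interpolate them in between. Near every crossing and every common
segment give the two bands different colours. Over the supports of the ports use
colour $2$. Wherever a band has to change colour, represent it by two overlapping
strips joined by a switch. All these strips have index $n+1$, and for narrow enough
bands those of the same colour have disjoint supports. Attach the bands to the
ports by switches. Finally, on each common segment put a coupler that realizes the
corresponding factor of $U^a$.

The \emph{block of $a$} is this finite system of strips and couplers, including the
ports at the $c_j$ but not those at $0$. A switch passes the amplitude of a wire
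unchanged to the next strip, and the two unused ends are joined only to each other.
Hence, for solutions of $L_0u=0$, the amplitudes on active rays at the ends of the
wires satisfy $(y,x')=U^a(x,z)$.

\smallskip
\emph{The operator.} Let $r_0<1/10$ and $0<r_{n+1}<\varrho_nr_n$. At $c_o=0$ place
ports of index $0$, stopped at radius $r_0$, with cores reaching outwards to $2r_0$
and supports in $|x|<3r_0$. For $a\in\TT_n$ transport the block of $a$ by the map
$x\mapsto c_a+r_nx$, pushing forward the vector fields. Put $c_{aj}=c_a+r_nc_j$,
and stop the ports at $c_{aj}$ at radius $r_{n+1}$. The blocks fit together because
the ports are dilation invariant.

The blocks of all vertices $\succeq a$ lie in the closed half-disc $\Pi_a$ of
radius $r_n$ about $c_a$, and the half-discs of one level are disjoint. So the
network is locally finite outside the Cantor set
$\bigcap_n\bigcup_{a\in\TT_n}\Pi_a$. Let $L_0$ be its operator, and define
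\[
L=\mu L_0\mu,\qquad\mu(x)=\log(1/x_2).
\]
Here $\mu\ge1$ on the network. This replaces each field $b$ by $\mu^2b$ and
multiplies each coupler by $\mu^2$. Thus $L$ has the form \eqref{L} and satisfies
(i).

From now on, amplitudes are those of $\mu u$. The equation $Lu=u$ means that
$L_0(\mu u)=\mu^{-2}(\mu u)$. It differs from the equation considered above by the
term $-\mu^{-2}w$ in the expression for $\partial_tw$. For $a\in\TT_n$ let
$\inn_a(u),\out_a(u)\in M_n$ be the amplitudes on the active rays of the entrance
and exit ports at $c_a$, taken at $\rho=r_n$. These traces exist when $u$ and $Lu$
are in $L^2$, because $w$ is then locally an $H^1$ function of $t$ with values in
$L^2(ds)$.

Suppose that $Lu=u$ on the cores of all strips. Let $x$ consist of $\inn_a(u)$ and
the free inputs of the block of $a$, and let $x'$ consist of $\out_a(u)$ and its
free outputs. Put $y_j=\inn_{aj}(u)$ and $z_j=\out_{aj}(u)$. Then
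\begin{equation}\label{scat}
(y,x')=\widetilde U^a(x,z).
\end{equation}
Here $\widetilde U^a$ is multiplication by a matrix function of $s\in E_{n+1}$. It
is obtained by inserting, before, between and after the factors of $U^a$, diagonal
matrices with entries $\exp(-\int\mu^{-2}dt)$, the integrals being taken along the
corresponding pieces of the wires and ports.

\begin{lem}\label{radii}
The radii $r_n$ can be chosen so that {\rm(ii)} holds and, for every $a\in\TT_n$,
the operator $\widetilde U^a_{11}$ is invertible, $\|\widetilde U^a_{12}\|<1$, and
the expressions \eqref{K} formed with $U^a$ and with $\widetilde U^a$ differ by at
most $\ve_n$ for every contraction $Z$.
\end{lem}

\begin{proof}
Let $C_n$ denote constants that depend on the blocks of level $n$ but not on the
radii. On $\Pi_a$ we have $\mu\ge|\log r_n|$. On the ports at $c_{aj}$ we have
$\mu\ge|\log\rho|$ and $|dt|=d\rho/\rho$. Therefore each of the integrals above is
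at most
\[
\frac{C_n}{\log^2r_n}+2\int_0^{r_n}\frac{d\rho}{\rho\log^2\rho}
=\frac{C_n}{\log^2r_n}+\frac2{|\log r_n|}.
\]
So $\|\widetilde U^a-U^a\|\to0$ as $r_n\to0$, uniformly in $r_{n+1}$. Since
$U^a_{11}$ is invertible and $\|U^a_{12}\|<1$, the assertions about
$\widetilde U^a$ hold for all small $r_n$.

Dilations do not change the bounds for $\nabla b$ or for the couplers. So on level
$n$ both are bounded by $C_n$, including at the stopped ends of the ports. As $b$
vanishes on the axis, $|b|\le C_nx_2$, and hence $|\nabla(\mu^2b)|\le3C_n\mu^2$.
The contributions of level $n$ to $\|A_j\|_{W^{1,p}}$ and $\|B\|_{L^p}$ are thus at
most $C_n'\|\mu^2\|_{L^p(\Pi_a)}$, which tends to zero with $r_n$. Choose the $r_n$
successively so that, in addition, these contributions are at most $2^{-n}$ for
$1\le p\le n+1$. Then the series over all levels converge for every finite $p$.
\end{proof}

Fix such radii, and let $G$ be a realization of $L$ in $\Omega\supset\Pi$. We count
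the entrance port at $c_o$ among the free inputs. A \emph{source} is a function
$f\in L^2$ that vanishes outside the active rays in the leads of finitely many free
inputs. Its \emph{response} is $u=(1-G)^{-1}f$. By \eqref{weak}, $u-Lu=f$, so
\eqref{scat} applies to $u$.

On a lead, the equation $\partial_tw=-\mu^{-2}w$ has no nonzero solution that is
square integrable at $t=-\infty$. So the amplitude at a free input depends only on
the part of $f$ in its own lead, and it is zero if that part is zero. It can be
given any value $w_0(s)$: take the source that corresponds to $w=\chi(t)w_0(s)$,
where $\chi$ is a cut-off function with $\chi(t_0)=1$.

\begin{lem}\label{active}
Every response vanishes outside the active rays.
\end{lem}

\begin{proof}
Outside the Cantor set and the supports of the strips of colour $i$, the equation
gives $u_i=f_i=0$. Fix $m$. From the support of each strip of index $\nu\le m$
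remove the rays with $s\in E_\nu^m$. Let $\Theta$ multiply $u_i$ by the indicator
of what remains of these strips of colour $i$. By the definitions of $E_\nu^m$ and
of a coupler, two coupled rays are either both kept by $\Theta$ or both discarded.
So $\Theta$ commutes with $B$.

By Friedrichs' lemma, the operator of each strip, with the field $\mu^2b$, is
skew-adjoint on its maximal domain. It generates the unitary group of the flow of
$\mu^2b$, and so it commutes with $\Theta$. The corresponding component of $u$ lies
in its domain, because strips of one colour have disjoint supports and $B$ is
locally bounded in $\Pi$. Only finitely many strips are involved, so
$\Re(\Theta Lu,u)=0$. Hence $\|\Theta u\|^2=\Re(\Theta f,u)=0$. It remains to let
$m\to\infty$.
\end{proof}

Let $\mathcal U_a$ be the linear space of responses to those sources that vanish in
the blocks of all vertices $\succeq a$.

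\begin{lem}\label{energy}
If $G$ is local, then $\|\out_a(u)\|\le\|\inn_a(u)\|$ for all $u\in\mathcal U_a$.
\end{lem}

\begin{proof}
Let $a\in\TT_n$. Define a real diagonal multiplier $\psi$ on the strips as follows.
It is $1$ on the strips in the blocks of all vertices $\succeq a$. On the two ports
at $c_a$ it is a smooth monotone function of $\rho$, equal to $1$ for
$\rho\le r_n$ and to $0$ for $\rho\ge r_n+\delta$. On all other strips it is $0$.
For small $\delta$ it commutes with $B$, and $\psi f=0$.

Take $\varphi\in C_0^\infty(\RR^2)$ equal to $1$ on $\Pi_a$ and to $0$ on the other
half-discs of level $n$. By locality, $\varphi u\in\mathcal D(G)$. The functions
$\varphi$ and $\psi$ agree on all but finitely many strips. By Lemma~\ref{active},
$(\psi-\varphi)u$ therefore has compact support in $\Pi$, and $L$ maps it into
$L^2$. By Friedrichs' lemma it belongs to
$\mathcal D(L_{\min})\subset\mathcal D(G)$. Thus $\psi u\in\mathcal D(G)$, and
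\[
0\ge2\Re(L\psi u,\psi u)=2\|\psi u\|^2-\sum\iint\partial_t(\psi^2)\,|w|^2\,dt\,ds,
\]
where the sum is over the two ports at $c_a$. As $t$ increases, $\psi$ rises from
$0$ to $1$ on the entrance port and falls from $1$ to $0$ on the exit port. So the
sum tends to $\|\inn_a(u)\|^2-\|\out_a(u)\|^2$ as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It remains to prove (iii). Suppose that $G$ is local. By Lemma~\ref{energy}, the
rule
\[
V_a:\ \inn_a(u)\mapsto\out_a(u),\qquad u\in\mathcal U_a,
\]
defines a contraction on a linear subspace of $M_n$. We show by induction on $n$
that this subspace is all of $M_n$. For the root this holds because its entrance
port is a free input.

Assume it for $a\in\TT_n$, and put $\mathcal U'=\bigcap_j\mathcal U_{aj}$. This
space contains the responses to sources at the free inputs of the block of $a$, and
these give the free inputs arbitrary values. It also contains $\mathcal U_a$, on
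which these free inputs vanish while $\inn_a(u)$ is arbitrary. Hence the vector $x$
in \eqref{scat} takes all values in $\CC^{k_n}\otimes M_{n+1}$ as $u$ runs through
$\mathcal U'$. Extend each $V_{aj}$ to a contraction $Z_j$ in $M_{n+1}$. For
$u\in\mathcal U'$ we have $z=Zy$, so
\[
y=(1-\widetilde U^a_{12}Z)^{-1}\widetilde U^a_{11}x .
\]
By Lemma~\ref{radii}, $y$ also takes all values. So every $V_{aj}$ is defined
everywhere, which completes the induction.

For $u\in\mathcal U_a$ we have $x=(\inn_a(u),0)$. Hence \eqref{scat} shows that
$V_a$ is the compression to the first $d_n$ coordinates of the expression
\eqref{K}, formed with $\widetilde U^a$ and $Z=\diag(V_{aj})$. By
Lemma~\ref{radii}, the contractions $V_a$ satisfy \eqref{rec}. This contradicts
Lemma~\ref{tree}.
\end{proof}

A semigroup $T(t)$ in $L^2(\Omega;\CC^N)$ has \emph{finite propagation speed} if,
for some $c$, the support of $T(t)u$ always lies within distance $ct$ of the
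support of $u$.

\begin{cor}\label{speed}
Let $L$ and $\Omega$ be as in Theorem~\ref{main}. There is no contraction
$C_0$-semigroup in $L^2(\Omega;\CC^2)$ with finite propagation speed whose
trajectories are weak solutions of \eqref{L}.
\end{cor}

\begin{proof}
Let $G$ generate such a semigroup $T(t)$. Then \eqref{weak} holds, so $G^*$ is a
realization of $-L$. Applying \eqref{weak} to $G^*$, we find that $G=G^{**}$ is a
realization of $L$.

Let $\varphi\in C_0^\infty(\RR^2)$. Divide the plane into a grid of squares $Q$ of
side $t$, and let $\varphi_t$ equal, on each square, the value $\varphi_Q$ of
$\varphi$ at its centre. Then $\|\varphi-\varphi_t\|_\infty=O(t)$ and
\[
\varphi_tT(t)-T(t)\varphi_t=\sum_{j\in\mathbb Z^2,\ |j|\le c+2}\ \sum_Q
(\varphi_{Q+tj}-\varphi_Q)\,1_{Q+tj}\,T(t)\,1_Q .
\]
The terms of an inner sum have orthogonal initial spaces and orthogonal ranges, so
each inner sum has norm $O(t)$. Hence $\|\varphi T(t)-T(t)\varphi\|=O(t)$, and
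$\|T(t)\varphi u-\varphi u\|=O(t)$ for $u\in\mathcal D(G)$. In a Hilbert space this
implies $\varphi u\in\mathcal D(G)$. So $G$ is local, which is impossible.
\end{proof}

\begin{rem}\rm
One cannot take $p=\infty$ in (ii), since $L$ is then essentially skew-adjoint in
$\RR^2$ and its closure is local \cite{Fr}. Nor can one take $N=1$ in the
half-plane. A scalar equation with coefficients smooth in $\Omega$ is solved by
transport along its characteristics, with zero inflow, and this semigroup has
finite propagation speed.
\end{rem}

For $\Omega=\Pi$ the principal coefficients of our example tend to zero at the
boundary. The last theorem shows that no such example is elliptic. As in the
theorems of Krein, Langer and Shkalikov, compactness allows us to pass to a weak
limit in a quadratic identity.

\begin{tm}\label{ell}
Let $\Omega\subset\RR^d$ be any bounded open set, and let the coefficients of
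\eqref{L} be smooth in $\Omega$. Suppose that $\sum A_j(x)\xi_j$ is invertible for
all $x\in\Omega$ and $\xi\in\RR^d\setminus\{0\}$, and that $A_j(x)\to0$ as
$x\to\partial\Omega$. Then $L$ has a local realization.
\end{tm}

\begin{proof}
Choose $\chi_n\in C_0^\infty(\Omega)$ with $0\le\chi_n\le1$, equal to $1$ on any
given compact subset for large $n$. The operators $G_n=\chi_nL\chi_n$ are
skew-adjoint on their maximal domains. Passing to a subsequence, we may assume that
$R_n=(1-G_n)^{-1}$ converges weakly to an operator $R$. In the limit,
\[
\Re(Rf,f)\ge\|Rf\|^2,\qquad(1-L)Rf=f,\qquad R(1-L)v=v
\]
for $f\in L^2$ and $v\in C_0^\infty(\Omega)$. Hence $R$ is injective and
$G=1-R^{-1}$ is a realization of $L$.

For $\varphi\in C_0^\infty(\RR^d)$ put $A_\varphi=\sum A_j\partial_j\varphi$. Then
\[
\varphi R_nf=R_n(\varphi f-\chi_n^2A_\varphi R_nf).
\]
By interior elliptic regularity and the Rellich theorem, $R_nf\to Rf$ in
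$L^2_{\rm loc}(\Omega)$. Since $\|R_nf\|\le\|f\|$ and $A_\varphi$ tends to zero at
the boundary, $\chi_n^2A_\varphi R_nf\to A_\varphi Rf$ in $L^2(\Omega)$. Therefore
$\varphi Rf=R(\varphi f-A_\varphi Rf)\in\mathcal D(G)$, and $G$ is local.
\end{proof}

We do not know whether Theorem~\ref{ell} holds without the decay of the $A_j$, or
whether a system with constant coefficients has a local realization in every open
set.

\end{document}
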